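\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\m}{\mathcal}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}

\begin{document}

\title{The Erd\H{o}s Matching Conjecture and its rainbow and product versions for $n\ge ks+O(k+s)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rainbow matching of families $\m F_1,\dots,\m F_{s+1}\subset\binom{[n]}k$ is a choice of pairwise disjoint sets $F_i\in\m F_i$. For $s=1$, having no rainbow matching means being cross-intersecting. For general $s$, the central extremal problem is the Erd\H{o}s Matching Conjecture, together with its rainbow version. For unrestricted $k$ and large $s$, Frankl and Kupavskii proved the one-family conjecture when $n\ge\frac53sk-\frac23s$.

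We prove both conjectures for all $k,s\ge1$ and $n\ge(k+C)(s+C)$, where $C$ is an absolute constant, and we determine the extremal families. Thus the coefficient $5/3$ is replaced by the best possible coefficient $1$, and the error term $O(k+s)$ has the best possible order. In the same range we determine the maximum of $|\m F_1|\cdots|\m F_{s+1}|$, which extends Pyber's theorem to any number of families. The proof combines independent sampling in shifted families with the equality case of a small-deviation inequality for Poisson sums.
\end{abstract}

\section{Introduction}

Write $[n]=\{1,\dots,n\}$ and $[a,b]=\{a,\dots,b\}$, and let $\binom Xk$ be the set of $k$-element subsets of $X$. Two families are \emph{cross-intersecting} if no member of one is disjoint from a member of the other. A family is \emph{non-trivial} if its members have no common element. The Erd\H{o}s--Ko--Rado and Hilton--Milner theorems have the following product forms.

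\begin{theorem}[Pyber \cite{Pyber}]\label{pyber}
If $n\ge2k$ and $\m A,\m B\subset\binom{[n]}k$ are cross-intersecting, then $|\m A||\m B|\le\binom{n-1}{k-1}^2$.
\end{theorem}

\begin{theorem}[Huang \cite{Huang}]\label{huang}
If $n\ge2k\ge6$ and $\m A,\m B\subset\binom{[n]}k$ are non-trivial and cross-intersecting, then $|\m A||\m B|\le\big(\binom{n-1}{k-1}-\binom{n-k-1}{k-1}+1\big)^2$.
\end{theorem}

Frankl and Wang \cite{FW} obtained Theorem~\ref{huang} independently for $k\ge8$, and Wu and Zhang \cite{WZ1,WZ2} extended it to different uniformities and to cross $t$-intersecting families. So the problem of forbidding two disjoint representatives is well understood. Much less is known when $s+1$ disjoint representatives are forbidden.

A \emph{rainbow matching} of $\m F_1,\dots,\m F_{s+1}$ consists of pairwise disjoint sets $F_1\in\m F_1,\dots,F_{s+1}\in\m F_{s+1}$. Let $\nu(\m F)$ be the largest number of pairwise disjoint members of $\m F$. There are two natural families with $\nu\le s$. One is $\binom{[k(s+1)-1]}k$, and the other is
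\[
\m C_k(S):=\Big\{F\in\tbinom{[n]}k:F\cap S\ne\emptyset\Big\},\qquad |S|=s.
\]

\begin{conjecture}[Erd\H{o}s \cite{Erdos}]\label{emc}
If $n\ge k(s+1)$, $\m F\subset\binom{[n]}k$ and $\nu(\m F)\le s$, then
\[
|\m F|\le\max\left\{\binom{k(s+1)-1}k,\ \binom nk-\binom{n-s}k\right\}.
\]
\end{conjecture}

\begin{conjecture}[Aharoni--Howard \cite{AH}, Huang--Loh--Sudakov \cite{HLS}]\label{remc}
The same bound holds for $\min_i|\m F_i|$ whenever $\m F_1,\dots,\m F_{s+1}\subset\binom{[n]}k$ have no rainbow matching.
\end{conjecture}

Erd\H{o}s proved Conjecture~\ref{emc} for $n\ge n_0(k,s)$. The range was extended to $n>2k^3s$ by Bollob\'as, Daykin and Erd\H{o}s \cite{BDE}, to $n>3k^2(s+1)$ by Huang, Loh and Sudakov \cite{HLS}, and to $n\ge(2s+1)k-s$ by Frankl \cite{Frankl}. Frankl and Kupavskii \cite{FK} reached $n\ge\frac53sk-\frac23s$ for all $k$ and all $s\ge s_0$. For \emph{fixed} $k$ and $s\ge s_0(k)$, Cao, Liu and Zhang \cite{CLZ} recently reached $n\ge(k+1)s$. Conjecture~\ref{remc} was proved for $n\ge C_0(s+1)k$, with a large constant $C_0$, by Keevash, Lifshitz, Long and Minzer \cite{KLLM}, and for $n>3e(s+1)k$ and $s>10^7$ by Kupavskii \cite{Kup}.

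Our main result brings the coefficient of $ks$ down to $1$ in both conjectures. It assumes no relation between $k$ and $s$, and it allows different uniformities.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k,s\ge1$, $n\ge(k+C)(s+C)$ and $1\le k_1,\dots,k_{s+1}\le k$. Suppose that $\m F_i\subset\binom{[n]}{k_i}$ and
\[
|\m F_i|\ge\binom n{k_i}-\binom{n-s}{k_i}\qquad(1\le i\le s+1).
\]
Then either $\m F_1,\dots,\m F_{s+1}$ have a rainbow matching, or there is an $s$-set $S$ such that $\m F_i=\m C_{k_i}(S)$ for all $i$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge(k+C)(s+C)$. If $\m F\subset\binom{[n]}k$ and $\nu(\m F)\le s$, then $|\m F|\le\binom nk-\binom{n-s}k$, with equality only for the families $\m C_k(S)$, $|S|=s$.
\end{corollary}

This range is optimal up to the value of $C$. Let $k\ge2$ and $n=k(s+1)-1+\lfloor s/4\rfloor$. Then $\binom{[k(s+1)-1]}k$ contains more than three quarters of all $k$-sets, while $\m C_k(S)$ misses a fraction at least $(1-1/k)^k\ge1/4$ of them. Hence, for $k\ge2$, the value of $n$ from which $\m C_k(S)$ is extremal is $ks+\Theta(k+s)$.

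Huang, Loh and Sudakov \cite{HLS} also asked for the maximum product of the sizes of families with no rainbow matching. Lu and Yu \cite{LY} answered this in a range where $n$ is large in terms of $k$. We obtain the following extension of Theorem~\ref{pyber}.

\begin{theorem}\label{thm:product}
There is an absolute constant $C$ such that, if $k,s\ge1$, $n\ge(k+C)(s+C)$ and $\m F_1,\dots,\m F_{s+1}\subset\binom{[n]}k$ have no rainbow matching, then
\[
\prod_{i=1}^{s+1}|\m F_i|\le\binom{n-1}{k-1}^2\binom nk^{s-1}.
\]
\end{theorem}

Equality is attained by two copies of $\m C_k(\{1\})$ and $s-1$ copies of $\binom{[n]}k$.

\paragraph{Method.}
The link between fractional matchings and small-deviation inequalities, such as the one conjectured by Feige \cite{Feige}, is due to Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite{AFHRRS}. It is also the basis of \cite{CLZ}. The usual ways of turning a fractional matching into a matching need $k$ to be small. We observe that shifted families do not need them. Sets sampled independently can be pushed apart as long as no initial segment $[m]$ is overloaded. The load of $[m]$ fluctuates by about $\sqrt m$, and a reserve of $\varepsilon s+Cm/s$ points covers this for all $m$ at once when $\varepsilon C$ is large, whatever $k$ is.

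The small-deviation inequality we need is Theorem~\ref{poisson}. Its proof adapts the chain argument of Vlassis and Thomas \cite{VT} to Poisson sums and then applies Gr\"unbaum's inequality, as the recent proofs of Feige's conjecture do \cite{FHW,NW}. The inequality itself follows from those works. We also need its equality case, so we give a complete proof. To pass from an asymptotic bound to an exact one, we split the families according to the first $s+1$ elements, following Frankl \cite{Frankl}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} from Lemma~\ref{key}. Sections~\ref{sec:poisson} and~\ref{sec:weights} contain the probabilistic estimates, and Section~\ref{sec:key} proves Lemma~\ref{key}. Theorem~\ref{thm:product} is proved in Section~\ref{sec:product}, and Section~\ref{sec:concluding} describes what remains open.

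\section{Preliminaries}\label{sec:prelim}

{\bf Notation.}
\begin{itemize}
\item The \emph{density} of $\m F\subset\binom Xk$ is $\mu(\m F):=|\m F|/\binom{|X|}k$. For $W\subset X$, $\mu_W(\m F)$ is the density of $\m F\cap\binom Wk$ in $\binom Wk$.
\item For a function $z$ and a set $B$, put $z(B):=\sum_{x\in B}z(x)$.
\item A random $k$-subset of $X$ is \emph{$K$-bounded on $X$} if it takes each value with probability at most $K/\binom{|X|}k$. Then $\E f\le K\,\E_0f$ for $f\ge0$, and $\E f\le(K\,\E_0f^2)^{1/2}$ for every $f$, where $\E_0$ refers to the uniform distribution.
\item For $x<y$, the shift $S_{x,y}$ replaces $y$ by $x$ in each member that contains $y$ but not $x$, unless the resulting set is already a member. A family is \emph{shifted} if every shift fixes it. A shifted family is closed under decreasing the elements of a member, and its restriction to a subset of the ground set is shifted.
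\item Asymptotic notation refers to a sequence of instances, and is uniform in the index $i$ of a family.
\end{itemize}

The following result covers bounded $s$.

\begin{theorem}[Keevash--Lifshitz--Long--Minzer \cite{KLLM}]\label{kllm}
There is an absolute constant $C_0$ such that the conclusion of Theorem~\ref{thm:main} holds when its condition on $n$ is replaced by $n\ge C_0(s+1)k$.
\end{theorem}

Applying the same shift to all families preserves their sizes and the absence of a rainbow matching \cite{HLS}. After finitely many shifts, all families are shifted. For the equality case we need to undo a shift.

\begin{lemma}\label{unshift}
Let $s\ge2$ and $n\ge k(s+1)$, and let $\m F_1,\dots,\m F_{s+1}\subset\binom{[n]}k$ have no rainbow matching. If $|S|=s$ and $S_{x,y}(\m F_i)=\m C_k(S)$ for all $i$, then there is an $s$-set $S'$ with $\m F_i=\m C_k(S')$ for all $i$.
\end{lemma}

\begin{proof}
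For each $(k-1)$-set $B$ avoiding $x$ and $y$, the shift preserves the number of members among $B\cup\{x\}$ and $B\cup\{y\}$. It affects no other sets. So $S'=S$ works unless $|S\cap\{x,y\}|=1$. In that case put $S_0=S\setminus\{x,y\}$. Each $\m F_i$ contains all $k$-sets meeting $S_0$. For each $(k-1)$-set $B$ avoiding $S_0\cup\{x,y\}$, there is exactly one $c_i(B)\in\{x,y\}$ with $B\cup\{c_i(B)\}\in\m F_i$.

If $i\ne i'$ and $B\cap B'=\emptyset$, then $c_i(B)=c_{i'}(B')$. Otherwise the two sets extend to a rainbow matching by $s-1$ sets meeting $S_0$. Any two indices differ from a third one, and any two sets $B$ are disjoint from a third one, since $n-s-1\ge3(k-1)$. Hence $c_i(B)$ is a constant $c$, and $S'=S_0\cup\{c\}$ works.
\end{proof}

The next lemma is folklore.

\begin{lemma}\label{prefix}
Let $\m G_1,\dots,\m G_r\subset\binom{[N]}\ell$ be shifted. If there are $B_i\in\m G_i$ with $\sum_i|B_i\cap[m]|\le m$ for all $m\in[N]$, then the families have a rainbow matching.
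\end{lemma}

\begin{proof}
List the pairs $(x,i)$ with $x\in B_i$ in non-decreasing order of $x$. By assumption, the $q$-th pair $(x,i)$ has $x\ge q$. Replace $x$ by $q$ in $B_i$, for every $q$. The new sets are pairwise disjoint, and they belong to the respective families because no element has increased.
\end{proof}

\begin{lemma}\label{conc}
Let $\m F\subset\binom Xk$ be shifted, with density $\mu=1-\gamma$. Let $h\ge1$, and let $W\subset X$ be a uniformly random set of a given size at least $hk$. Then $\P(\mu_W(\m F)\le\mu/2)\le e^{-h\mu/8}$. If $\gamma\le1/64$, then also $\P(\mu_W(\m F)<2/3)\le\gamma^{h/6}$.
\end{lemma}

\begin{proof}
Arrange $X$ in a uniformly random sequence, let $W$ consist of the first $|W|$ terms, and cut the first $hk$ terms into $h$ blocks of size $k$. Let $\eta$ count the blocks that are not in $\m F$. Then $\E(\eta\mid W)=h(1-\mu_W(\m F))$.

A random permutation is negatively associated \cite{JP}: if $f_1,\dots,f_h$ are non-negative non-decreasing functions of disjoint sets of its coordinates, then $\E\prod f_q\le\prod\E f_q$. Since $\m F$ is shifted, the indicator that a block is not in $\m F$ is a non-decreasing function of its entries. With Jensen's inequality we get, for $\lambda\ge1$,
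\[
\E\lambda^{h(1-\mu_W(\m F))}\le\E\lambda^{\eta}\le(\mu+\gamma\lambda)^h.
\]
Markov's inequality with $\lambda=2$ bounds the first probability by $(2^{\mu/2}(1-\mu/2))^h\le e^{-h\mu/8}$. For $\gamma>0$, the choice $\lambda=1/\gamma$ bounds the second by $(2\gamma^{1/3})^h\le\gamma^{h/6}$. The case $\gamma=0$ is trivial.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:reduction}

The theorem rests on the following lemma. For $j=0$ it is an asymptotic version of the theorem, with stability. Allowing a few sparse families is what leads to the exact bound.

\begin{lemma}\label{key}
Consider a sequence of instances in which $\ell,r,D\to\infty$ and
\[
(\ell+D)(r+D)\le N=(1+o(1))\ell r,\qquad 0\le j=o(r).
\]
Put $b=\lfloor\sqrt{jr}/20\rfloor$. Let $\m G_1,\dots,\m G_r\subset\binom{[N]}\ell$ be shifted families with no rainbow matching, such that
\begin{itemize}
\item[\rm(a)] for $i\le j$, at least $\frac j{400r}\binom N\ell$ members of $\m G_i$ avoid $[b]$;
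\item[\rm(b)] for $i>j$, we have $\mu(\m G_i)\ge1-1/e-o(1)$.
\end{itemize}
Then, for all but $o(r)$ indices $i$, only $o\big(\binom N\ell\big)$ members of $\m G_i$ avoid $[r]$. In particular, $\min_{i>j}\mu(\m G_i)\le1-1/e+o(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there is a counterexample for every positive integer $C$, and let $C\to\infty$. Theorem~\ref{kllm} gives $Ck\le n<C_0(s+1)k$, so $s\to\infty$.

We first make $k$ as large as possible. Put $D=\lfloor\sqrt{\min\{C,s\}}\rfloor$, and let $k'$ be the largest integer with $n\ge(k'+D)(s+D)$. Then $k'\ge k+C-D$. Hence $D=o(k')$, $D=o(s)$ and $n=(1+o(1))k's$. Let $\m F'_i$ consist of the $k'$-sets that contain a member of $\m F_i$. These families have no rainbow matching.

If more than $\binom{n-s}{k'}$ sets of size $k'$ were outside $\m F_i'$, then by the Kruskal--Katona theorem they would have more than $\binom{n-s}{k_i}$ subsets of size $k_i$, none of them in $\m F_i$. This is impossible, so $|\m F'_i|\ge\binom n{k'}-\binom{n-s}{k'}$. If $\m F_i'=\m C_{k'}(S)$, then every member of $\m F_i$ meets $S$, and so $\m F_i=\m C_{k_i}(S)$.

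We now shift the families $\m F_i'$, use Lemma~\ref{unshift}, and drop the primes. We obtain
\[
k,s,D\to\infty,\qquad (k+D)(s+D)\le n=(1+o(1))ks,
\]
and shifted families $\m F_1,\dots,\m F_{s+1}\subset\binom{[n]}k$ with no rainbow matching. Each has size at least $|\m C_k([s])|$, and they are not all equal to $\m C_k([s])$.

Let $\m A_i=\m F_i\cap\binom{[s+1,n]}k$, and let $\alpha_i$ be its density in $\binom{[s+1,n]}k$. Order the families so that $\alpha_1\ge\dots\ge\alpha_{s+1}$. Then $\alpha_1>0$. Since $\mu(\m C_k([s]))\to1-1/e$, Lemma~\ref{key} applies with $N=n$, $\ell=k$, $r=s+1$, $j=0$, and $D-1$ in place of $D$. It gives
\begin{equation}\label{small}
\alpha_i=o(1)\quad\text{for all but $o(s)$ indices $i$.}
\end{equation}

From now on put $Y=[s+2,n]$, $N=|Y|$, $\ell=k-1$ and $t=(n-s)/k$. Then $t=(1+o(1))s$ and $\binom{n-s}k=t\binom N\ell$. For $x\in[s+1]$ define the shifted family
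\[
\m L_i(x):=\Big\{B\in\tbinom Y\ell:B\cup\{x\}\in\m F_i\Big\},
\]
and let $1-\gamma_i(x)$ be its density. We have $\m L_i(1)\supset\dots\supset\m L_i(s+1)$. The number of members of $\m C_k([s])$ missing from $\m F_i$ is at most $|\m A_i|$, so $\sum_{x\le s}\gamma_i(x)\le\alpha_it$. Therefore
\begin{equation}\label{links}
\gamma_i(s+1-j)\le\alpha_it/j\qquad(1\le j\le s).
\end{equation}

\begin{claim}\label{shadow}
Let $b\ge0$ and $G=[s+1,s+b+1]$, and let $\m S$ consist of the members of $\m L_i(s+1)$ that avoid $G$. Then at most $(t+b)|\m S|$ members of $\m A_i$ have at most one element in $G$.
\end{claim}

\begin{proof}
If $A\in\m A_i$ has exactly one element in $G$, then $A\setminus G\in\m S$ by shiftedness. There are at most $(b+1)|\m S|$ such sets. If $A$ avoids $G$, then all $k$ of its $\ell$-subsets are in $\m S$. There are at most $|\m S|(N-\ell)/k=(t-1)|\m S|$ such sets.
\end{proof}

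{\bf Case 1: $\alpha_1t>1/64$.}
Let $j$ be the least positive integer with $\alpha_{j+1}t\le j/64$. By \eqref{small}, $j$ exists and $j=o(s)$. We have $\alpha_jt>j/128$, by minimality if $j\ge2$ and by the case assumption if $j=1$. Put $r=s+1$ and
\[
\m G_i=\m L_i(s+1)\quad(i\le j),\qquad \m G_i=\m L_i(s+1-j)\quad(i>j).
\]
These families have no rainbow matching. Indeed, we could add the elements of $[s+2-j,s+1]$ to the first $j$ sets of such a matching, and the elements of $[s+1-j]$ to the other sets, one element to each.

By \eqref{links}, $\mu(\m G_i)\ge63/64$ for $i>j$. Now let $i\le j$ and $b=\lfloor\sqrt{jr}/20\rfloor$, and take $G$ as in Claim~\ref{shadow}. The fraction of $k$-subsets of $[s+1,n]$ with at least two elements in $G$ is at most $\binom{b+1}2t^{-2}\le j/(512t)$. So at least $\frac{3j}{512}\binom N\ell$ members of $\m A_i$ have at most one element in $G$. As $t+b\le2r$, Claim~\ref{shadow} shows that at least $\frac j{400r}\binom N\ell$ members of $\m G_i$ avoid the first $b$ elements of $Y$. Finally, $N\ge(\ell+D-1)(r+D-1)$. Lemma~\ref{key} now gives $63/64\le1-1/e+o(1)$, a contradiction.

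{\bf Case 2: $\alpha_1t\le1/64$.}
By \eqref{links}, $\gamma_i(s)\le\alpha_1t\le1/64$ for all $i$. Choose $B\in\binom Y\ell$ uniformly, and put $W=Y\setminus B$ and $h=\lfloor|W|/\ell\rfloor=(1+o(1))s$. By Lemma~\ref{conc}, the probability that $\mu_W(\m L_i(s))<2/3$ for some $i\ge2$ is at most
\[
s(\alpha_1t)^{h/6}\le st\,64^{1-h/6}\alpha_1=o(\alpha_1).
\]
Claim~\ref{shadow} with $b=0$ gives $\P(B\in\m L_1(s+1))\ge\alpha_1>0$. So we can fix $B\in\m L_1(s+1)$ such that $\mu_W(\m L_i(s))\ge2/3$ for all $i\ge2$.

We have $|W|\ge(\ell+D-1)(s+D-1)$ and $2/3>1-1/e$. By Lemma~\ref{key} with $j=0$ and $r=s$, the families $\m L_2(s),\dots,\m L_{s+1}(s)$ have a rainbow matching inside $W$. Add the elements of $[s]$ to its sets, one to each, and add $s+1$ to $B$. This is a rainbow matching of $\m F_1,\dots,\m F_{s+1}$, a contradiction.
\end{proof}

\section{A small-deviation inequality and its equality case}\label{sec:poisson}

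Put $\varphi(y)=\min\{y^2,|y|\}$. For $\xi\in\mathbb R$, the function
\[
\kappa_\xi(y)=\frac{e^{i\xi y}-1-i\xi y}{\varphi(y)}
\]
extends continuously to the compact interval $[-1,\infty]$, with $\kappa_\xi(0)=-\xi^2/2$ and $\kappa_\xi(\infty)=-i\xi$. For a finite measure $\rho$ on $[0,\infty]$, let $V_\rho$ be the random variable with
\[
\E e^{i\xi V_\rho}=\exp\int\kappa_\xi\,d\rho.
\]
It is the sum of three independent terms: a centred Gaussian of variance $\rho\{0\}$, the constant $-\rho\{\infty\}$, and the centred sum of the points of a Poisson process on $(0,\infty)$ with intensity $\Lambda(dy)=\rho(dy)/\varphi(y)$. We call these points the \emph{jumps}. Weak convergence of $\rho$ implies convergence of $V_\rho$ in distribution.

\begin{theorem}\label{poisson}
If $\rho$ is a probability measure on $[0,\infty]$, then $\P(V_\rho\ge0)\le1-1/e$. Equality holds only if $\rho$ is the point mass $\delta_1$, in which case $V_\rho+1$ is Poisson with mean $1$.
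\end{theorem}

Let $E_1,E_2,\dots$ be independent exponential variables with mean $1$. The inequality in the next lemma is a case of Gr\"unbaum's theorem \cite{Gru}.

\begin{lemma}\label{grunbaum}
If $T=\sum_{i\le q}y_iE_i$ with all $y_i>0$, then $\P(T\le\E T)\le1-1/e$. If this probability tends to $1-1/e$ along a sequence of such sums, then $\max_iy_i^2/\sum_iy_i^2\to1$.
\end{lemma}

\begin{proof}
The variable $T$ has a log-concave density, so $H(x)=\P(T>x)$ is log-concave. As $H(T)$ is uniform on $(0,1)$, Jensen's inequality gives $\ln H(\E T)\ge\E\ln H(T)=-1$. This argument applies to any log-concave density. Equality forces $\ln H$ to be affine on the support, so that the distribution is a translated exponential.

For the second statement, normalize so that $\sum y_i^2=1$. The fourth moments of $T-\E T$ are at most $9$. So every subsequential limit of $T-\E T$ is log-concave with mean $0$ and variance $1$, and third moments converge. The limit attains equality above, so it has the distribution of $E_1-1$. Hence $2\sum y_i^3=\E(T-\E T)^3\to2$, which forces $\max y_i\to1$.
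\end{proof}

Let $\mathbf y=(y_1,y_2,\dots)$ be a sequence taking finitely many positive values. For $t>0$, let $M_{\mathbf y}(t)$ be the largest $q\ge0$ with $\sum_{i\le q}y_iE_i\le t$. An \emph{interleaving} of $\mathbf y$ and $\mathbf z$ is a sequence built by repeatedly taking the first unused term of one of them.

\begin{lemma}\label{merge}
For any two such sequences $\mathbf y,\mathbf z$ and any $a,b>0$, there is a random interleaving $\mathbf u$, independent of the $E_i$, with the following property. For all $i,j\ge0$, the probability that the first $M_{\mathbf u}(a+b)$ terms of $\mathbf u$ consist of $i$ terms of $\mathbf y$ and $j$ terms of $\mathbf z$ equals $\P(M_{\mathbf y}(a)=i)\,\P(M_{\mathbf z}(b)=j)$.
\end{lemma}

\begin{proof}
Put $t=a+b$. Let $f_i$ and $g_j$ be the densities of $\sum_{q\le i}y_qE_q$ and $\sum_{q\le j}z_qE_q$, with $f_0=g_0=\delta_0$. Integrating over the last exponential variable gives
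\begin{equation}\label{state}
\P(M_{\mathbf y}(a)=i)=y_{i+1}f_{i+1}(a),
\end{equation}
and likewise for any other sequence and time. For $(i,j)\ne(0,0)$ define
\[
I_{i,j}=\int_{-\infty}^af_i(x)g_j(t-x)\,dx,\qquad J_{i,j}=\int_{-\infty}^\infty f_i(x)g_j(t-x)\,dx,\qquad\psi_{i,j}=I_{i,j}/J_{i,j}.
\]
Thus $\psi_{0,j}=1$ and $\psi_{i,0}=0$. For $i\ge1$, log-concavity makes $f_i(x-u)/f_i(x)$ non-decreasing in $x>0$ for each $u\ge0$. Averaging over $u$ shows that $f_{i+1}/f_i$ is non-decreasing. The same holds for $g_{j+1}/g_j$. Hence $\psi_{i,j}$ is non-increasing in $i$ and non-decreasing in $j$.

Let $U$ be uniform on $(0,1)$. In state $(i,j)$, that is, after $i$ terms of $\mathbf y$ and $j$ terms of $\mathbf z$, take $y_{i+1}$ if $U\le\psi_{i+1,j+1}$, and take $z_{j+1}$ otherwise. By monotonicity and induction on $i+j$, the state $(i,j)$ is visited exactly when $\psi_{i+1,j}<U\le\psi_{i,j+1}$. Write $y=y_{i+1}$, $z=z_{j+1}$ and $\psi=\psi_{i+1,j+1}$. By \eqref{state} applied to $\mathbf u$, the probability in the lemma is
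\begin{align}
&(\psi-\psi_{i+1,j})\,yJ_{i+1,j}+(\psi_{i,j+1}-\psi)\,zJ_{i,j+1}\notag\\
&\qquad=\psi\,(yJ_{i+1,j}-zJ_{i,j+1})-(yI_{i+1,j}-zI_{i,j+1}).\label{flow}
\end{align}
Put $f=f_{i+1}$ and $g=g_{j+1}$. As distributions on $\mathbb R$, we have $f_i=f+yf'$ and $g_j=g+zg'$. So
\[
yf(x)g_j(t-x)-zf_i(x)g(t-x)=(y-z)f(x)g(t-x)-yz\,\frac d{dx}\big(f(x)g(t-x)\big).
\]
Integrating over $\mathbb R$ and over $(-\infty,a]$ gives
\[
yJ_{i+1,j}-zJ_{i,j+1}=(y-z)J_{i+1,j+1},\qquad yI_{i+1,j}-zI_{i,j+1}=(y-z)I_{i+1,j+1}-yzf(a)g(b).
\]
Since $\psi J_{i+1,j+1}=I_{i+1,j+1}$, the expression \eqref{flow} equals $yf(a)\cdot zg(b)$. By \eqref{state}, this is the required product.
\end{proof}

Let $Q$ denote the sum of the squares of all jumps except one largest jump.

\begin{lemma}\label{finite}
If $\rho\ne0$ has finite support in $(0,\infty)$, then $\P(V_\rho\ge0)\le1-1/e$. If this probability tends to $1-1/e$ along a sequence of such measures with bounded total mass, then $Q\cdot\mathbf 1_{\{V_\rho<0\}}\to0$ in probability.
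\end{lemma}

\begin{proof}
Here $V_\rho$ is the sum of the jumps minus $\theta=\sum_yy\Lambda\{y\}$. For the constant sequence $\mathbf y=(y,y,\dots)$, the variable $M_{\mathbf y}(y\Lambda\{y\})$ is Poisson with mean $\Lambda\{y\}$. Merge these sequences one at a time by Lemma~\ref{merge}, conditioning each time on the sequence already built. We get a random sequence $\mathbf u$ whose first $M_{\mathbf u}(\theta)$ terms are distributed as the multiset of jumps.

Let $q$ be the least index with $u_1+\dots+u_q\ge\theta$, and put $T=\sum_{i\le q}u_iE_i$. Then $V_\rho\ge0$ if and only if $T\le\theta$. Since $\theta\le\E(T\mid\mathbf u)$, Lemma~\ref{grunbaum} gives $\P(T\le\theta\mid\mathbf u)\le1-1/e$. This proves the first statement.

In the second statement, $\P(T\le\theta\mid\mathbf u)\to1-1/e$ in probability. Put $u^*=\max_{i\le q}u_i$ and $Q^*=\sum_{i\le q}u_i^2-(u^*)^2$. By Lemma~\ref{grunbaum}, $Q^*/(u^*)^2\to0$ in probability. When $T\le\theta$, the term $u^*$ is a jump. So for $R\ge1$,
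\[
\P(u^*>R)\le2\Lambda((R,\infty))+o(1)=O(1/R)+o(1).
\]
Thus $Q^*\to0$ in probability. When $V_\rho<0$, all jumps are among $u_1,\dots,u_q$, and so $Q\le Q^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
If $\Lambda=0$, then $\P(V_\rho\ge0)\le1/2$. Otherwise fix $u>0$ with $\Lambda((u,\infty))>0$. Let $\rho^\varepsilon$ be obtained by multiplying $\rho$ by $1-\varepsilon$ on $(u,\infty)$. We can couple the variables so that, with probability $1-O(\varepsilon)$,
\[
V_{\rho^\varepsilon}=V_\rho+\varepsilon\int_{(u,\infty)}y\,d\Lambda>V_\rho.
\]
So $\P(V_{\rho^\varepsilon}>0)\ge\P(V_\rho\ge0)-O(\varepsilon)$. Approximate $\rho^\varepsilon$ weakly by measures with finite support in $(0,\infty)$, and let $\varepsilon\to0$. As the half-line $(0,\infty)$ is open, this yields such measures $\rho_h\to\rho$ with
\[
\liminf_h\P(V_{\rho_h}\ge0)\ge\P(V_\rho\ge0).
\]
Lemma~\ref{finite} now gives the inequality.

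Suppose that equality holds. Then $Q\cdot\mathbf 1_{\{V_{\rho_h}<0\}}\to0$ in probability, while $\P(V_{\rho_h}<0)\ge1/e$. Choose $u_h\to0$ so slowly that $\rho_h((0,u_h])\to\rho\{0\}$. The sum of the squares of the jumps of size at most $u_h$ has mean tending to $\rho\{0\}$ and variance $O(u_h^2)$. So $Q\ge\rho\{0\}-o(1)$ with probability $1-o(1)$. It follows that $\rho\{0\}=0$.

For any $u>0$ with $\rho\{u\}=0$, the variable $V_{\rho_h}$ and the number of its jumps exceeding $u$ converge jointly in distribution, by convergence of characteristic functions. Two jumps exceeding $u$ force $Q>u^2$. Hence, almost surely on the event $V_\rho<0$, there is at most one jump. In particular, $\Lambda$ has finite total mass $\lambda$. So $V_\rho$ is the sum of the jumps minus $\theta=\int y\,d\Lambda+\rho\{\infty\}$.

We must have $\Lambda((0,\theta/2))=0$, since otherwise, with positive probability, there would be exactly two jumps and their sum would be less than $\theta$. Put $\lambda'=\Lambda([\theta/2,\theta))$. Then $\theta\ge\int y\,d\Lambda\ge\theta(\lambda-\lambda'/2)$, so $\lambda\le1+\lambda'/2$ and $\lambda'\le2$. Therefore
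\[
e^{-1}=\P(V_\rho<0)=e^{-\lambda}(1+\lambda')\ge e^{-1}\cdot e^{-\lambda'/2}(1+\lambda').
\]
Since $1+x>e^{x/2}$ on $(0,2]$, we get $\lambda'=0$ and then $\lambda=1$. All jumps are now at least $\theta$ and $\int y\,d\Lambda\le\theta$, so $\Lambda=\delta_\theta$ and $\rho\{\infty\}=0$. Finally, $\rho$ has mass $1$, so $\theta=1$.
\end{proof}

\section{The weight of a random set}\label{sec:weights}

Let $B$ be a uniformly random $\ell$-subset of a finite set $Y$, and put $p=\ell/|Y|$. Let $v:Y\to[-1,\infty)$ satisfy $v(Y)=0$. The \emph{scale} of $v$ is the least $\sigma\ge1$ with
\[
p\sum_{x\in Y}\varphi(v(x)/\sigma)\le1.
\]

\begin{lemma}\label{weights}
Consider a sequence of instances with $\ell\to\infty$, $p\to0$ and $D\to\infty$. Suppose that $\tau\ge D-o(\sigma)$ and $\P(v(B)\ge\tau)\ge1-1/e-o(1)$. Put $Z=\{x:v(x)>\sigma/2\}$. Then $\tau=o(\sigma)$, $p|Z|\to1$, and
\[
v(B)/\sigma-|B\cap Z|+1\to0\quad\text{in probability.}
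\]
\end{lemma}

\begin{proof}
We start with a general estimate. Let $(\Delta_x)_{x\in Y}$ be an exchangeable integer-valued vector, and let $z:Y\to\mathbb R$ have average $\bar z$. Then
\begin{equation}\label{exch}
\E\Big|\sum_x\Delta_x(z(x)-\bar z)\Big|\le\sqrt{2q}+2q,\qquad\text{where }q=\E\Delta_x^2\cdot\sum_{x'}\varphi(z(x')).
\end{equation}
To see this, write $z=z'+z''$, where $z'$ keeps the values of modulus at most $1$, and centre both parts. By exchangeability, the first part contributes a variable with second moment $(\E\Delta_x^2-\E\Delta_x\Delta_{x'})\sum(z'-\bar z')^2\le2q$, where $x\ne x'$. The second part contributes at most $2\,\E|\Delta_x|\sum|z''|\le2q$.

Put $y=v/\sigma$. Taking $\Delta=\mathbf 1_B$ in \eqref{exch} gives $\E|y(B)|\le4$. Hence $\tau=O(\sigma)$, and so $\sigma\to\infty$. It follows that
\[
\rho^*=p\sum_{x\in Y}\varphi(y(x))\,\delta_{y(x)}
\]
is a probability measure on $[-1/\sigma,\infty]$. Consider any subsequence along which $\rho^*$ converges weakly. The limit $\rho$ is a probability measure on $[0,\infty]$.

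We compare $B$ with a Poisson sample, as in H\'ajek \cite{Hajek}. Let $P_x$, $x\in Y$, be independent Poisson variables with mean $p$, and let $B'=\{x:P_x\ge1\}$. Generate $B$ from $B'$ by adding or deleting uniformly random elements until the size is $\ell$. The vector $\Delta_x=P_x-\mathbf 1_B(x)$ is exchangeable, and
\[
\E\Delta_x^2\le2\,\E(P_x-\mathbf 1_{B'}(x))^2+2\,\E\big||B'|-\ell\big|/|Y|=O(p^2+p/\sqrt\ell)=o(p).
\]
By \eqref{exch}, $y(B)-\sum_xP_xy(x)\to0$ in probability. Since $y(Y)=0$, the sum $\sum_xP_xy(x)$ has characteristic function $\exp\int\kappa_\xi\,d\rho^*$. So $y(B)\to V_\rho$ in distribution. As $\tau/\sigma\ge-o(1)$, we get $\P(V_\rho\ge0)\ge1-1/e$. Theorem~\ref{poisson} gives $\rho=\delta_1$.

Thus $\rho^*\to\delta_1$ along the whole sequence. Since $\P(V_{\delta_1}>0)=1-2/e$, we have $\tau=o(\sigma)$. Put $z=y-\mathbf 1_Z$. The functions $\mathbf 1_{\{u>1/2\}}/\varphi(u)$ and $\varphi(u-\mathbf 1_{\{u>1/2\}})/\varphi(u)$ are bounded, and continuous at $u=1$. Integrating them against $\rho^*$ gives $p|Z|\to1$ and $p\sum_x\varphi(z(x))\to0$. By \eqref{exch}, $z(B)-\E z(B)\to0$ in probability. Finally, $\E z(B)=-p|Z|\to-1$.
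\end{proof}

\section{Sampling in shifted families: Proof of Lemma \ref{key}}\label{sec:key}

\begin{proof}[Proof of Lemma \ref{key}]
The hypotheses imply $D=o(r)$. Put
\[
p=\frac\ell N,\qquad a=\big\lceil r\max\{j/r,1/D\}^{1/3}\big\rceil,\qquad K=D^{1/3},\qquad\theta=\frac D{2(r+D)},\qquad Y=[a+1,N].
\]
We shall use the relations
\begin{equation}\label{param}
pr\le1,\qquad a=o(r),\qquad\sqrt{jr}=o(a),\qquad K=o(a\theta),\qquad(1-\theta)|Y|\ge r(\ell+D-1).
\end{equation}
The last one holds because $|Y|\ge(\ell+D-1)(r+D)$. Since $pa\to0$, a uniform $\ell$-subset of $[N]$ lies in $Y$ with probability $1-o(1)$. Hence $\mu_Y(\m G_i)\ge1-1/e-o(1)$ for $i>j$.

For $i\le j$, let $B_i$ be uniform among the members of $\m G_i$ that avoid $[b]$. It is $K_i$-bounded on $[N]$ with $K_i=400r/j$. For $i>j$, call a distribution of $B_i$ \emph{admissible} if it is supported on $\m G_i\cap\binom Y\ell$ and is $K$-bounded on $Y$. Admissible distributions exist, they form a compact convex set, and they are $K_i$-bounded on $[N]$ with $K_i=2K$. Note that $\sum_iK_i\le3Kr$. For $1\le m\le|Y|$ put
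\[
X(m)=\sum_{i=1}^r|B_i\cap[a+1,a+m]|.
\]

\begin{claim}\label{round}
No choice of admissible distributions satisfies $\E X(m)\le a/4+(1-\theta)m$ for all $m$.
\end{claim}

\begin{proof}
Suppose that some choice does, and sample $B_1,\dots,B_r$ independently. We show that the condition of Lemma~\ref{prefix} holds with probability $1-o(1)$. This is a contradiction.

Only the sets $B_i$ with $i\le j$ can meet $[a]$. If $j\ge1$, then
\[
\E\sum_{i\le j}|B_i\cap[a]|\le j\sqrt{(400r/j)(pa+p^2a^2)}=o(\sqrt{jr})=o(b).
\]
So with probability $1-o(1)$ we have $\sum_i|B_i\cap[a]|\le b\le a/4$. This is trivial if $j=0$. Since all the sets avoid $[b]$, the condition of Lemma~\ref{prefix} then holds for all $m\le a$.

Let $I\subset Y$ be a non-empty interval, and put $\lambda=p|I|\le|I|/r$. For a uniform $\ell$-subset of $[N]$, the size of its intersection with $I$ has mean $\lambda$, variance at most $\lambda$, and fourth central moment at most $\lambda+3\lambda^2$. (These bounds hold for the binomial distribution, and sampling without replacement does not increase the expectation of a convex function of the sum \cite{Hoeffding}.) So $|B_i\cap I|$ has variance at most $K_i\lambda$ and fourth central moment at most $16K_i(\lambda+3\lambda^2)$. By independence, $X_I=\sum_i|B_i\cap I|$ satisfies
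\[
\E(X_I-\E X_I)^4\le3(3Kr\lambda)^2+48Kr(\lambda+3\lambda^2)\le220K^2|I|^2.
\]
An initial segment of $Y$ of length at most $2^h$ is a disjoint union of dyadic intervals, at most one of each length. There are at most $2^{h-g}$ relevant intervals of length $2^g$. By the triangle inequality in $L^4$,
\[
\Big\|\max_{m\le2^h}|X(m)-\E X(m)|\Big\|_4\le\sum_{g=0}^h\big(2^{h-g}\cdot220K^24^g\big)^{1/4}=O\big(\sqrt{K2^h}\big).
\]
Apply Markov's inequality to each range $2^{h-1}<m\le2^h$. We obtain
\[
\P\big(X(m)-\E X(m)>a/2+\theta m\text{ for some }m\big)\le\sum_{h\ge0}\frac{O(K^24^h)}{(a+\theta2^h)^4}=O\Big(\frac{K^2}{a^2\theta^2}\Big)=o(1).
\]
So with probability $1-o(1)$ we have $X(m)\le3a/4+m$, and hence $\sum_i|B_i\cap[a+m]|\le a+m$, for all $m$.
\end{proof}

The attainable vectors $(\E X(m))_m$ form a compact convex set. By Claim~\ref{round} and separation, there are numbers $c_m\ge0$, not all zero, such that every admissible choice satisfies
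\[
\sum_mc_m\E X(m)>\sum_mc_m\big(a/4+(1-\theta)m\big).
\]
Define $w:Y\to[0,\infty)$ by $w(a+x)=\sum_{m\ge x}c_m$. This function is non-increasing, and its maximum is $w^*=\sum_mc_m$. Normalize so that $w(Y)=|Y|$. Put $v=w-1$, and let $\sigma$ be the scale of $v$ for $\ell$-subsets of $Y$. The inequality above says that $\sum_i\E w(B_i\cap Y)>aw^*/4+(1-\theta)|Y|$. By \eqref{param}, every admissible choice therefore satisfies
\begin{equation}\label{dual}
\sum_{i=1}^r\E v(B_i\cap Y)>aw^*/4+r(D-1).
\end{equation}

We next bound the terms with $i\le j$. Let $H=\{x\in Y:v(x)>\sigma\}$. Let $z$ equal $v/\sigma$ on $Y\setminus H$ and $0$ elsewhere on $[N]$. The definition of the scale and $v(Y)=0$ give
\[
p\sum_xz(x)^2\le1,\qquad p\,|z(Y)|=p\,v(H)/\sigma\le1,\qquad p|H|\le1.
\]
So for a uniform $\ell$-subset $A$ of $[N]$ we have $\E z(A)^2\le2$ and $\E|A\cap H|^2\le2$. Since $v(B_i\cap Y)\le\sigma z(B_i)+w^*|B_i\cap H|$, we get
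\[
\sum_{i\le j}\E v(B_i\cap Y)\le\sqrt{800jr}\,(\sigma+w^*)\le o(r\sigma)+aw^*/4.
\]
For $i>j$, let $\tau_i$ be the minimum of $\E v(B_i)$ over admissible distributions. Then \eqref{dual} yields
\begin{equation}\label{average}
\frac1{r-j}\sum_{i>j}\tau_i\ge D-1-o(\sigma).
\end{equation}

Now let $B$ be uniform in $\binom Y\ell$. For each $i>j$ we have
\begin{equation}\label{below}
\P\big(B\in\m G_i,\ v(B)<\tau_i\big)<1/K.
\end{equation}
Otherwise, conditioning on this event would give an admissible distribution with mean below $\tau_i$. In particular, $\tau=\max_i\tau_i$ satisfies $\P(v(B)\ge\tau)\ge1-1/e-o(1)$. By \eqref{average}, Lemma~\ref{weights} applies with $D-1$ in place of $D$. It gives $\tau=o(\sigma)$. Together with \eqref{average}, this shows that $\tau_i\ge-\sigma/2$ for all but $o(r)$ indices $i>j$.

Let $Z$ be the set from Lemma~\ref{weights}. It is an initial segment of $Y$, because $v$ is non-increasing, and $|Z|=(1+o(1))r$. For the indices just found, \eqref{below} and Lemma~\ref{weights} give
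\[
\P(B\in\m G_i,\ B\cap Z=\emptyset)\le1/K+\P\big(v(B)\ge-\sigma/2,\ B\cap Z=\emptyset\big)=o(1).
\]
The set $[a]\cup(Z\setminus[r])$ has $o(r)$ elements, so only $o\big(\binom N\ell\big)$ sets of size $\ell$ meet it. Hence only $o\big(\binom N\ell\big)$ members of $\m G_i$ avoid $[r]$. The last statement of the lemma follows, since the $\ell$-sets meeting $[r]$ have density $1-1/e+o(1)$.
\end{proof}

\section{The product bound: Proof of Theorem \ref{thm:product}}\label{sec:product}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Take $C$ at least as large as in Theorem~\ref{thm:main}, and large enough for the estimates below. Then $p=k/n\le1/C$ is small. We may assume that the families are shifted and that their densities satisfy $\mu_1\le\dots\le\mu_{s+1}$. Suppose that $\prod_i\mu_i>p^2$, and put $\delta=-\sum_{i\ge3}\ln\mu_i$.

Let $A_1,\dots,A_{s+1}$ be a uniformly random sequence of pairwise disjoint $k$-sets. Let $q_i$ be the probability that $A_1\in\m F_1,\dots,A_i\in\m F_i$. Every non-trivial eigenvalue of the Kneser graph has modulus at most $p/(1-p)$ times the degree \cite{Lovasz}. So, with $u=\sqrt{\mu_1\mu_2}>pe^{\delta/2}$,
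\[
q_2\ge u^2-\frac p{1-p}\,u\sqrt{(1-\mu_1)(1-\mu_2)}\ge u(u-p)>p^2\delta/2.
\]
Here we used $\sqrt{(1-\mu_1)(1-\mu_2)}\le1-u\le1-p$.

Let $j$ be the number of indices with $\mu_i<63/64$, or $2$ if that number is smaller. Then $j=O(\ln(1/p))$, so $jk\le n/2$. Put $h=\lfloor n/(2k)\rfloor$. We claim that
\begin{equation}\label{qj}
q_j>p^c\delta\quad\text{for an absolute constant }c.
\end{equation}
For $j=2$ this was just shown. If $j\ge3$, then $\delta\ge1/64$, and $\mu_i>p^{2/3}$ for all $i\ge3$. Apply Lemma~\ref{conc} to the complement of $A_1\cup\dots\cup A_{i-1}$. For $3\le i\le j$ it gives
\[
q_i\ge\big(q_{i-1}-e^{-h\mu_i/8}\big)\mu_i/2,\qquad\text{where }e^{-h\mu_i/8}\le\exp(-p^{-1/3}/20).
\]
The error term is smaller than any fixed power of $p$, while $\prod_{3\le i\le j}(\mu_i/4)\ge p^24^{-j}=p^{O(1)}$. So $q_i\ge q_{i-1}\mu_i/4$ by induction on $i$, and \eqref{qj} follows.

Let $W=[n]\setminus(A_1\cup\dots\cup A_j)$. By Lemma~\ref{conc}, the probability that $\mu_W(\m F_i)<2/3$ for some $i>j$ is at most
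\[
\sum_{i>j}(1-\mu_i)^{h/6}\le64^{1-h/6}\delta\le p^c\delta<q_j.
\]
So there are pairwise disjoint sets $A_i\in\m F_i$, $i\le j$, such that $\mu_W(\m F_i)\ge2/3$ for all $i>j$. If at most one family remains, we can complete a rainbow matching at once. Otherwise put $s'=s-j\ge1$. We have $|W|\ge(k+C)(s'+C)$, and the $k$-subsets of $W$ that meet a fixed $s'$-subset have density at most
\[
1-\Big(1-\frac{s'}{|W|-k+1}\Big)^k\le1-\Big(1-\frac1{k+1}\Big)^k<\frac23.
\]
By Theorem~\ref{thm:main}, the families $\m F_{j+1},\dots,\m F_{s+1}$ have a rainbow matching inside $W$. Adding $A_1,\dots,A_j$ to it gives a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We have not proved Conjectures~\ref{emc} and~\ref{remc} in full. Our theorem leaves the window $k(s+1)\le n<(k+C)(s+C)$, which contains the change from one extremal family to the other. The proof uses compactness, and we have not computed $C$.

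The two terms of the error $O(k+s)$ play different roles. The term $Ck$ provides the reserve $\theta m$ in Claim~\ref{round}. The term $Cs$ provides the constant reserve, and it makes the negative weights negligible in Lemma~\ref{weights}. Closer to $n=k(s+1)$, the limiting variable can have negative jumps, and these correspond to the family $\binom{[k(s+1)-1]}k$. So a sharp two-sided form of Theorem~\ref{poisson} is a natural next step.

It would also be interesting to extend Theorem~\ref{huang} in the way that Theorem~\ref{thm:product} extends Theorem~\ref{pyber}. What is the maximum of $\prod_i|\m F_i|$ over non-trivial families with no rainbow matching, when $n\ge(k+C)(s+C)$?

\end{document}
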